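# Elliptic RSOS models for all simple Lie algebras and the Kirillov–Kuniba–Nakanishi–Suzuki conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simple Lie algebra, every level and all Kirillov–Reshetikhin modules allowed at that level, we construct elliptic RSOS face weights. We prove that their transfer matrices satisfy the level-restricted T-system, and we obtain restricted elliptic quantum groups in the sense of Anić and Felder in all types. There are two main ingredients. First, modules over a quantum loop algebra at a root of unity are tilting over the finite quantum group whenever their spectral parameters lie in a suitable window. Second, every Baxterization of the braiding of a ribbon fusion category has a canonical elliptic deformation. We also prove, in all types, the conjecture of Kirillov and Kuniba–Nakanishi–Suzuki on quantum dimensions and Lee's refinement of it in the fusion ring.

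## 1. Introduction

### 1.1 Notation

Let $\mathfrak g$ be a complex simple Lie algebra with nodes $I$, Cartan matrix $C_{ab}=\langle\alpha_b,\alpha_a^\vee\rangle$, lacing number $r$ and dual Coxeter number $h^\vee$. Put $d_a=r$ if $\alpha_a$ is long and $d_a=1$ otherwise, and put $t_a=r/d_a$. Fix a level $\ell\ge1$ and set
$$H=rh^\vee,\qquad N=r(\ell+h^\vee),\qquad q=e^{\pi i/N},\qquad q_a=q^{d_a}.$$

Let $\mathcal U\supset\mathcal U(\mathfrak g)$ be the quantum loop algebra and the quantum group at $q$, both with divided powers. Let $\mathcal C(\mathfrak g,\ell)$ be the fusion category of tilting $\mathcal U(\mathfrak g)$-modules modulo negligible morphisms. Its simple objects are indexed by the set $P_\ell$ of dominant weights of level at most $\ell$.

Let $\beta$ be the usual homomorphism from the character ring of $\mathfrak g$ onto the fusion ring. Let $Q^{(a)}_m$ be the character of the Kirillov–Reshetikhin (KR) module $W^{(a)}_m$, and put $x^{(a)}_m=\beta(Q^{(a)}_m)$.

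### 1.2 Previous results

**Face weights.** Explicit elliptic RSOS weights are known for $\mathfrak{sl}_2$ [ABF], for the vector representations of classical algebras [JMO], for fused models of type $A$ [JKMO], and for the 7-dimensional representation of $G_2$ [KS]. For general $\mathfrak g$, the qKZ equation gives unrestricted weights [FR, JKOS].

Date, Jimbo and Okado [DJO], following [FR], study restricted models attached to vertex operators between integrable modules at generic $q$. To my knowledge, that low-temperature approach has not been shown in general to give the fusion-ring edge multiplicities, the critical limit or the truncated T-system.

**T-systems.** The thermodynamics of RSOS models for general $\mathfrak g$ was developed in [BR, KNS1]; see the survey [KNS2]. The truncation $T^{(a)}_{t_a\ell+1}=0$ of the transfer matrices is postulated in [KNS1, (3.21)] by analogy with type $A$.

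**Positivity.** The number of states on an edge of such a model should be a matrix entry of multiplication by $x^{(a)}_m$. This is an alternating sum, and even its nonnegativity was open.

Kirillov [Ki] and Kuniba, Nakanishi and Suzuki [KNS2, §14] conjectured positivity, symmetry and vanishing properties of the quantum dimension of $x^{(a)}_m$. Lee [Le] proved them in classical types, and Gleitz [Gl] in some cases of type $E$. Lee also conjectured positivity and periodicity of $x^{(a)}_m$ itself, and proved this in some cases.

**Hopf algebras.** Anić and Felder [AF] constructed restricted elliptic quantum groups, as $\pi^2$-graded Hopf algebras, for classical $\mathfrak g$. They expect such algebras to exist in all types.

**Elliptic Baxterization.** The problem of obtaining elliptic weights from categorical data is raised in [Fe]. It is described as open in [MSYYZ], where the category $\mathrm{Rep}(D_8)$ is treated.

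### 1.3 Results

Simple $\mathcal U$-modules are labelled by monomials in variables $Y_{a,x}$, with $a\in I$ and $x\in\mathbb C^\times$. A *window* is a set of $2N-H$ consecutive integers. A finite-dimensional module *lies in* a window if the labels of its composition factors involve only the $Y_{a,q^k}$ with $k$ in that window.

**Theorem A.** *Every $\mathcal U$-module lying in a window is a tilting $\mathcal U(\mathfrak g)$-module. Hence restriction and semisimplification give an exact monoidal functor $F$ from the modules in a given window to $\mathcal C(\mathfrak g,\ell)$.*

For $0\le m\le t_a(\ell+h^\vee/2)$, the specialization of $W^{(a)}_m$ lies in a window. Let $X^{(a)}_m$ be its image under $F$. Its class in the fusion ring is $x^{(a)}_m$.

**Theorem B.** *For all $\mathfrak g$, $\ell$ and $a$:*

1. *$X^{(a)}_m\neq0$ for $0\le m\le t_a\ell$.*
2. *$Z_a=X^{(a)}_{t_a\ell}$ is invertible, and $X^{(a)}_{t_a\ell-m}\cong Z_a\otimes (X^{(a)}_m)^*$ for $0\le m\le t_a\ell$.*
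3. *$x^{(a)}_m=0$ for $t_a\ell<m<t_a(\ell+h^\vee)$.*
4. *$x^{(a)}_{m+t_a(\ell+h^\vee)}=(-1)^{\langle2\rho,\omega_a^\vee\rangle}[Z_a]\,x^{(a)}_m$ for all $m\ge0$.*

*The quantum dimensions of the $X^{(a)}_m$, $0\le m\le t_a\ell$, are positive, symmetric under $m\mapsto t_a\ell-m$, and strictly increasing up to $\lfloor t_a\ell/2\rfloor$.*

Now let $\mathcal C$ be any ribbon fusion category over $\mathbb C$, with braiding $c$ and twist $\theta$. A *Baxterized family* is a family of objects with rational functions $R_{V,W}(z):V\otimes W\to W\otimes V$ such that
$$R_2(x)R_1(xy)R_2(y)=R_1(y)R_2(xy)R_1(x),\qquad R_{W,V}(1/z)R_{V,W}(z)=1,\tag{1}$$
and $R_{V,W}(0)=k_{V,W}\,c_{V,W}$ with $k_{V,W}\in\mathbb C^\times$. Here $R_1$ and $R_2$ act on the first two and the last two of three factors.

For $X\in\mathcal C$ and simple objects $\lambda,\mu$, put $\mathbf X_{\lambda\mu}=\operatorname{Hom}(\mu,\lambda\otimes X)$. Let $\pi$ be the groupoid with exactly one arrow from any simple object to any other. Then $X\mapsto\mathbf X$ is a monoidal functor to $\pi$-graded vector spaces [FeR], where
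$$(\mathbf V\otimes\mathbf W)_{\lambda\nu}=\bigoplus_\mu\mathbf V_{\lambda\mu}\otimes\mathbf W_{\mu\nu}.$$
A graded map $\mathbf V\otimes\mathbf W\to\mathbf W\otimes\mathbf V$ is a collection of *face weights* $\mathbf V_{\lambda\mu}\otimes\mathbf W_{\mu\nu}\to\mathbf W_{\lambda\kappa}\otimes\mathbf V_{\kappa\nu}$. For such maps the first equation of (1) is the star-triangle relation.

Let $D$ act on $\mathbf V_{\lambda\mu}\otimes\mathbf W_{\mu\nu}$ by $\theta_\mu$, and put $G_{V,W}(z)=R_{V,W}(0)^{-1}R_{V,W}(z)$. For $|p|<1$ define, with factors ordered from left to right,
$$J_{V,W}(z)=\prod_{n\ge1}D^{-n}G_{V,W}(p^nz)D^n,\qquad \mathsf R_{V,W}(z)=J_{W,V}(1/z)^{-1}R_{V,W}(z)J_{V,W}(z).\tag{2}$$

**Theorem C.** *For every Baxterized family, the graded maps $\mathsf R_{V,W}(z)$ are meromorphic on $\mathbb C^\times$, satisfy (1), and equal $R_{V,W}(z)$ at $p=0$. For $p\ne0$, the substitution $z\mapsto pz$ multiplies the face weight with corners $\lambda,\mu,\nu,\kappa$ by*
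$$k_{V,W}k_{W,V}\,\frac{\theta_\lambda\theta_\nu}{\theta_\mu\theta_\kappa}.\tag{3}$$

**Theorem D.** *The objects $X^{(a)}_m$, $1\le m\le t_a\ell$, form a Baxterized family in $\mathcal C(\mathfrak g,\ell)$. Its face weights (2), with heights in $P_\ell$, have the following properties.*

1. *The multipliers (3) are roots of unity, so the weights are elliptic functions of $\log z$. Also $\mathsf R_{V,V}(1)=1$. For $V=X^{(a)}_m$ with $m<t_a\ell$, the function $\mathsf R_{V,V}(z)$ is not scalar.*

2. *(Crossing.) Let $V=X^{(a)}_m$ and $V'=X^{(a^*)}_m$, where $\omega_{a^*}=-w_0\omega_a$. There are a constant $\xi=q^{\pm H}$, a nondegenerate graded pairing $\omega:\mathbf V'\otimes\mathbf V\to\mathbf 1$ and nonzero scalar functions $\alpha_W$ such that*
$$(1\otimes\omega)(\mathsf R_{V',W}(\xi z)\otimes1)(1\otimes\mathsf R_{V,W}(z))=\alpha_W(z)\,\omega\otimes1.\tag{4}$$

3. *On any periodic inhomogeneous row, the transfer matrices $T^{(a)}_m(z)$ commute. With $T^{(a)}_0=1$ and $T^{(a)}_{t_a\ell+1}=0$, they satisfy, for $1\le m\le t_a\ell$,*
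$$T^{(a)}_m(z)T^{(a)}_m(q_a^2z)=T^{(a)}_{m+1}(z)T^{(a)}_{m-1}(q_a^2z)+\prod_{j=0}^{m-1}g_a(q_a^{2j}z)\prod_{(b,n,k)\in S(a,m)}T^{(b)}_n(q^kz).\tag{5}$$
*Here $g_a$ is a scalar function and $S(a,m)$ is the usual index set of the T-system, recalled in §3.*

**Corollary E.** *For every self-dual node $a$ and $1\le m\le t_a\ell$, the relations of [AF, §5.3] built from $\mathsf R_{V,V}$, with $V=X^{(a)}_m$, define a $\pi^2$-graded Hopf algebra. Each $\mathbf X^{(b)}_n$ carries a representation of it with spectral parameter.*

A self-dual node exists except in type $A_{2n}$, which [AF] covers. So restricted elliptic quantum groups exist for every simple $\mathfrak g$ and every level.

Formula (2) is a categorical form of the product formulas for dynamical twists in [ABRR, JKOS] and of the connection matrices of [FR]. No claim is made about positivity of individual face weights, or about gauge equivalence with the weights of [DJO].

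## 2. Elliptic deformation

In this section $\mathcal C$ is any ribbon fusion category, taken strict. Its twist has finite order [EGNO, §8.18].

A graded map $\varphi:\mathbf X\to\mathbf X'$ is the same as a family of morphisms $\varphi^Y:Y\otimes X\to Y\otimes X'$ natural in $Y$. In these terms:

- $\varphi\otimes1_{\mathbf Z}$ is the family $\varphi^Y\otimes1_Z$;
- $1_{\mathbf Z}\otimes\varphi$ is the family $\varphi^{Y\otimes Z}$;
- $D$ is the family $\theta_{Y\otimes V}\otimes1_W$.

We enlarge the Baxterized family by the unit object, by shifted copies $V_x$ of its members, and by tensor products:
$$R_{V_x,W_y}(z)=R_{V,W}(xz/y),$$
$$R_{U\otimes V,W}=(R_{U,W}\otimes1)(1\otimes R_{V,W}),\qquad R_{U,V\otimes W}=(1\otimes R_{U,W})(R_{U,V}\otimes1).$$
The result is again a Baxterized family.

Since $D$ has finite order and $G(p^nz)=1+O(|p|^n)$, the product (2) converges to a meromorphic function on $\mathbb C$ with meromorphic inverse. It satisfies
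$$J(0)=1,\qquad J(z)=D^{-1}G(pz)J(pz)D.\tag{6}$$
If $R_{V,W}$ and $R_{W,V}$ have poles only on the unit circle, then $J_{V,W}(z)$ is holomorphic and invertible for $|pz|<1$.

Call a morphism $\varphi:A\to B$ between members of the family *compatible* if, for each member $W$,
$$(1\otimes\varphi)R_{A,W}(z)=\gamma(z)R_{B,W}(z)(\varphi\otimes1),\tag{7}$$
where $\gamma=\gamma_W$ is a rational function that is finite and nonzero at $0$ and $\infty$.

**Lemma 2.1.** *If (7) holds, then it holds for $\mathsf R$ with $\gamma$ replaced by*
$$\gamma^{\rm ell}(z)=\gamma(z)\prod_{n\ge1}\frac{\gamma(p^nz)\gamma(p^{-n}z)}{\gamma(0)\gamma(\infty)}.$$
*If $\gamma=1$, then $\varphi$ intertwines $J_{A,W}$ with $J_{B,W}$, and $J_{W,A}$ with $J_{W,B}$.*

*Proof.* The map $\varphi\otimes1$ intertwines $G_{A,W}(z)$ and $G_{B,W}(z)$ up to the factor $\gamma(z)/\gamma(0)$. By the inversion relation, $1\otimes\varphi$ intertwines $G_{W,A}(z)$ and $G_{W,B}(z)$ up to the factor $\gamma(\infty)/\gamma(1/z)$. Both maps commute with $D$, by naturality of $\theta$. Substitute in (2). ∎

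**Proposition 2.2.** *As meromorphic functions of $(x,y)$,*
$$J_{U_x\otimes V,W}(y)\,(J_{U,V}(x)\otimes1)=J_{U,V\otimes W_{1/y}}(x)\,(1\otimes J_{V,W}(y)).\tag{8}$$

*Proof.* It suffices to compare Taylor series at $x=y=0$ on $Y\otimes U\otimes V\otimes W$, with $Y$ simple. For this proof rescale each $R$ so that $R(0)=c$. This changes neither $J$ nor the Yang–Baxter equation.

On any reordering of $U,V,W$, let $D_i$ be $\theta_Y^{-1}$ times the twist of the tensor product of $Y$ with the first $i$ factors. The $D_i$ commute, and $D_3$ commutes with every morphism. The ribbon identity gives
$$c_1D_1c_1=D_2D_1^{-1},\qquad c_2c_1D_1c_1c_2=D_3D_2^{-1}.\tag{9}$$
Put $\varrho=c_2c_1D_1$. By (9) and the braid relation, $\varrho^2=c_1c_2D_2$ and $\varrho^3=D_3$. Naturality of $c$ gives $\varrho R_2=R_1\varrho$. Since $\varrho^3$ is central, also $R_1\varrho^{-2}=\varrho^{-2}R_2$.

Define
$$K_1(x,y)=\varrho^{-1}R_2(xy)R_1(x)=D_1^{-1}G_{U,V\otimes W_{1/y}}(x),$$
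$$K_2(x,y)=\varrho^{-2}R_1(xy)R_2(y)=D_2^{-1}G_{U_x\otimes V,W}(y).$$
Then
$$K_1(px,y)K_2(px,py)=\varrho^{-1}R_2(pxy)\varrho^{-2}\cdot R_2(px)R_1(p^2xy)R_2(py),$$
$$K_2(x,py)K_1(px,py)=\varrho^{-2}R_1(pxy)\varrho^{-1}\cdot R_1(py)R_2(p^2xy)R_1(px).$$
The factors before the dots agree because $\varrho R_2=R_1\varrho$. The factors after the dots agree by (1). Hence the operators
$$\mathcal A_1f=K_1(px,y)f(px,y)D_1,\qquad \mathcal A_2f=K_2(x,py)f(x,py)D_2$$
on power series commute.

A fixed point of $\mathcal A_2$ is determined by its value at $y=0$. Indeed, its coefficient $f_n$ of $y^n$ satisfies $f_n-p^nD_2^{-1}f_nD_2=(\text{earlier terms})$, and the operator on the left is invertible for $n\ge1$. Likewise, a fixed point of $\mathcal A_1$ is determined by its value at $x=0$.

Let $\Phi$ and $\Phi'$ be the left and right sides of (8). By (6) and naturality, $\mathcal A_2\Phi=\Phi$ and $\mathcal A_1\Phi'=\Phi'$. The series $\mathcal A_1\Phi$ is also fixed by $\mathcal A_2$. At $y=0$, both $\Phi$ and $\mathcal A_1\Phi$ equal $J_{U,V}(x)\otimes1$, by (6). So $\mathcal A_1\Phi=\Phi$. At $x=0$, both $\Phi$ and $\Phi'$ equal $1\otimes J_{V,W}(y)$. So $\Phi=\Phi'$. ∎

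**Proof of Theorem C.** The inversion relation and the case $p=0$ are immediate from (2).

Write $\Phi_{UVW}$ for the common value in (8). For other orderings, permute the spectral parameters along with the objects. By the Yang–Baxter equation, $R_{U,V}(x):U_x\otimes V\to V\otimes U_x$ is compatible with $\gamma=1$, and so is $R_{V,W}(y)$. Applying Lemma 2.1 to the left and right sides of (8) respectively gives
$$R_1(x)\Phi_{UVW}=\Phi_{VUW}\mathsf R_1(x),\qquad R_2(y)\Phi_{UVW}=\Phi_{UWV}\mathsf R_2(y).\tag{10}$$
So the Yang–Baxter equation for $R$ implies the one for $\mathsf R$.

For (3), equation (6) gives
$$J_{V,W}(pz)=G_{V,W}(pz)^{-1}D_1J_{V,W}(z)D_1^{-1},$$
$$J_{W,V}\big(\tfrac1{pz}\big)^{-1}=D_1^{-1}J_{W,V}(1/z)^{-1}G_{W,V}(1/z)^{-1}D_1.$$
We also have $R_{V,W}(pz)G_{V,W}(pz)^{-1}=k_{V,W}c$ and $G_{W,V}(1/z)^{-1}=k_{W,V}R_{V,W}(z)c$. Since $cD_1cD_1=D_2$ commutes with every morphism $Y\otimes V\otimes W\to Y\otimes W\otimes V$, we obtain
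$$\mathsf R_{V,W}(pz)=k_{V,W}k_{W,V}\,D_2D_1^{-1}\,\mathsf R_{V,W}(z)\,D_1^{-1}.$$
This is (3). ∎

Applying (10) twice and using both sides of (8) gives the *fusion formula*
$$\mathsf R_{U_x\otimes V,W}(z)\,(J_{U,V}(x)\otimes1)=(1\otimes J_{U,V}(x))\,(\mathsf R_{U,W}(xz)\otimes1)(1\otimes\mathsf R_{V,W}(z)).\tag{11}$$

**Lemma 2.3.** *Let $U,V,Z$ be members whose $R$-matrices have poles only on the unit circle, with $R_{V,V}(1)=1$ and $Z\ne0$. Let $e:U_x\otimes V\to Z$ be a compatible epimorphism, with $|x|=1$, and put $\omega=e\circ J_{U,V}(x)$.*

*Then no nonzero graded subspace $\mathbf K\subset\mathbf V$ satisfies $\omega(\mathbf U\otimes\mathbf K)=0$. If $Z$ is invertible, then $V$ is isomorphic to a subobject of $U^*\otimes Z$.*

*Proof.* By Lemma 2.1 and (11),
$$(1\otimes\omega)(\mathsf R_{U,W}(xz)\otimes1)(1\otimes\mathsf R_{V,W}(z))=\gamma_W^{\rm ell}(z)\,\mathsf R_{Z,W}(z)(\omega\otimes1).\tag{12}$$
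Take $W=V$, and let $\mathbf K$ be the largest graded subspace with $\omega(\mathbf U\otimes\mathbf K)=0$. The map $(1\otimes\omega)(\mathsf R_{U,V}\otimes1)$ kills $\mathbf U\otimes\mathbf V\otimes\mathbf K$. So (12) gives
$$\mathsf R_{V,V}(z)^{-1}(\mathbf V\otimes\mathbf K)\subset\mathbf K\otimes\mathbf V$$
for generic $z$. Letting $z\to1$, we get $\mathbf V\otimes\mathbf K\subset\mathbf K\otimes\mathbf V$.

Suppose $\mathbf K_{\mu\nu}\ne0$. Then $\mathbf K_{\lambda\mu}=\mathbf V_{\lambda\mu}$ for all $\lambda$, so $\omega$ vanishes in every degree ending at $\mu$. This is impossible, since $\omega$ is surjective and $\mathbf Z_{\kappa\mu}\neq0$ for some $\kappa$.

Now let $Z$ be invertible and $\nu$ simple. The only nonzero $\mathbf Z_{\lambda\nu}$ is a line, with $\lambda=\nu\otimes Z^*$. Hence $\mathbf V_{1\nu}=\operatorname{Hom}(\nu,V)$ embeds in the dual of $\mathbf U_{\lambda1}$. The dimension of $\mathbf U_{\lambda1}$ is the multiplicity of $\nu$ in $U^*\otimes Z$. ∎

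## 3. Quoted results

Let $\mathcal U_v$ be the quantum loop algebra over $\mathbb C(v)$. Its Chevalley generators are $E_i,F_i,K_i$ for $i\in\hat I=I\cup\{0\}$, where $-\alpha_0$ is the highest root. The coproduct is
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i.$$
All modules are finite-dimensional of type 1. We write $M_z$ for the twist of $M$ by $E_0\mapsto zE_0$, $F_0\mapsto z^{-1}F_0$.

We call a module *cyclic* if it is generated by a one-dimensional weight space $M_\lambda$ and all its weights are $\le\lambda$. A nonzero vector of highest weight is a *top vector*.

Write $y_{a,k}=Y_{a,v^k}$, and call $k$ the *parameter* of this variable. A monomial is *dominant* if it has no negative exponents. The monomial $A_{a,k}$ is $y_{a,k-d_a}y_{a,k+d_a}$ times inverses of certain $y_{b,j}$ with $|j-k|<d_a$.

The KR module $W^{(a)}_{m,k}$ is the simple module with highest monomial $\prod_{j=0}^{m-1}y_{a,k+2jd_a}$. It is *fundamental* if $m=1$. We put $W^{(a)}_m=W^{(a)}_{m,0}$.

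Let $\mathbb A=\mathbb C[v]_{(v-q)}$. A *lattice* in a $\mathcal U_v$-module $M$ is a weight-graded $\mathbb A$-lattice stable under all divided powers. Its reduction modulo $v-q$ is a $\mathcal U$-module $\overline M$.

**(F1)** [FM1, §§4, 6] The $q$-character is multiplicative, and the highest monomial of a simple module is dominant. Every monomial of $W^{(a)}_{1,k}$ is $y_{a,k}$ times a product of $A_{b,j}^{-1}$, and involves only parameters in $[k,k+H]$. The two duals of $W^{(a)}_{m,k}$ are $W^{(a^*)}_{m,k\pm H}$.

**(F2)** [Ka, §9] A tensor product of fundamental modules with monotone parameters is cyclic. The direction of monotonicity is fixed by the conventions. We call such a product *standard*.

**(F3)** Fundamental modules have global bases [Ka, §5]. By the filtration theorem for based modules [Lu, 27.1.7–27.1.8], the reduction of the resulting lattice has a Weyl filtration over $\mathcal U(\mathfrak g)$.

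**(F4)** [Na; He, §§3, 4, 6] Every monomial of $W^{(a)}_m$ other than the highest is the highest one times $A_{a,(2m-1)d_a}^{-1}$ times a product of $A_{b,j}^{-1}$. The module $W^{(a)}_{m,0}\otimes W^{(a)}_{m,2d_a}$ has exactly two composition factors, the simple modules
$$W^{(a)}_{m+1,0}\otimes W^{(a)}_{m-1,2d_a}\qquad\text{and}\qquad\bigotimes_{(b,n,k)\in S(a,m)}W^{(b)}_{n,k}.$$
The highest monomial of the second is that of the first times $\prod_{j=0}^{m-1}A_{a,(2j+1)d_a}^{-1}$. The pairs $(b,n)$ occurring in $S(a,m)$ are
$$\big(b,\lfloor(C_{ba}m-j)/C_{ab}\rfloor\big),\qquad C_{ab}<0,\quad 0\le j<-C_{ab}.$$
The resulting identity among the $Q^{(a)}_m$ is the *Q-system*.

**(F5)** [FR; AK] The universal $R$-matrix gives maps $M_z\otimes M'\to M'\otimes M_z$ that are power series in $z$. They are natural and multiplicative in $M$ and $M'$. Their constant term is one of the two standard braidings of $\mathcal U_v(\mathfrak g)$, and we give $\mathcal C(\mathfrak g,\ell)$ that braiding.

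For simple $V,W$ the map is $f_{V,W}(z)R_{V,W}(z)$, where $f_{V,W}$ is a scalar series. Here $R_{V,W}$ is rational, sends the product of the top vectors to their product in the other order, and satisfies (1).

**(F6)** [CP; FM2, Theorems 2.4 and 3.2] At every root of unity, simple $\mathcal U$-modules are classified by their highest monomials, which are dominant. The $q$-character of $\overline M$ is that of $M$ specialized at $v=q$.

**(F7)** [AP; Sa] The $\mathcal U(\mathfrak g)$-modules with a good filtration are closed under extensions, tensor products and cokernels of injections. A module is tilting if it and its dual have good filtrations. Short exact sequences of tilting modules split. The class of a tilting module in the fusion ring is $\beta$ of its character. Nonzero objects of $\mathcal C(\mathfrak g,\ell)$ have positive dimension.

## 4. The tilting theorem

We say that a tensor product of simple $\mathcal U_v$-modules lies in a window if the parameters of its highest monomial do. By (F1) and (F2), all its monomials then involve only $2N$ consecutive parameters. Since $q$ has order $2N$, we have:

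> (∗) On these monomials, specialization at $v=q$ is injective, and a monomial is dominant if and only if its specialization is.

**Lemma 4.1.** *(a) If a tensor product of fundamental modules has parameters in $[k,k']$, then so do all its dominant monomials.*

*(b) For a KR module $W$, each of $W$ and $W\otimes W$ has only one dominant monomial, counted with multiplicity. In particular $W\otimes W$ is simple.*

*Proof.* Let $\mathsf m$ have parameters in $[k,k']$, and suppose that $\mathsf m\prod A_{b,j}^{-1}$ is dominant, the product being nonempty. Let $j_+$ be the largest $j+d_b$ among the factors. Variables with parameter $j_+$ occur in the product, and only with negative exponent. They must be cancelled by $\mathsf m$, so $j_+\le k'$. In the same way, every $j-d_b$ is at least $k$. This gives (a).

For (b) take $[k,k']=[0,2(m-1)d_a]$. The factor $A^{-1}_{a,(2m-1)d_a}$ is then excluded, and (F4) applies. ∎

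**Lemma 4.2.** *A KR module in a window has simple reduction, and its lattice is unique up to a scalar. Reductions of fundamental modules are tilting.*

*Proof.* Lattices exist by (F2) and (F3). By Lemma 4.1(b), (∗) and (F6), the reduction has a single composition factor.

If $\Lambda'\subset\Lambda$ are lattices and $\Lambda'\not\subset(v-q)\Lambda$, simplicity of the reduction and Nakayama's lemma give $\Lambda'=\Lambda$. This proves uniqueness.

So every lattice in a fundamental module has Weyl-filtered reduction, by (F3). The dual of a fundamental module is fundamental, so the reduction is tilting. ∎

**Lemma 4.3.** *If $V$ and $S$ are cyclic $\mathcal U$-modules, then $V_z\otimes S$ is cyclic over $\mathbb C(z)$.*

*Proof.* Let $\mathcal U^+$ and $\mathcal U^-$ be generated by the $E_i^{(n)}$ and by the $F_i^{(n)}$ respectively, with $i\in\hat I$. We first show, following an argument of [AK], that $V=\mathcal U^+V_\lambda$, where $\lambda$ is the highest weight.

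Let $O$ be the Weyl orbit of $\lambda$. The spaces $V_\mu$ for $\mu\in O$ are lines. Suppose $\langle\mu,\alpha_i^\vee\rangle=-n\le0$. Then $F_i^{(k)}V_\mu=0$ for $k>0$, because $\mu-k\alpha_i$ is longer than $\lambda$. Hence $F_i^{(n)}E_i^{(n)}=1$ on $V_\mu$, and $E_i^{(n)}V_\mu=V_{s_i\mu}$.

Fix $\mu_0\in O$, and let $\Omega=\{\mu\in O:V_\mu\subset\mathcal U^+V_{\mu_0}\}$. By the last paragraph, $\sum_{\mu\in\Omega}\langle\mu,\alpha_i^\vee\rangle\ge0$, with equality only if $s_i\Omega=\Omega$. A positive linear combination of the $\alpha_i^\vee$, $i\in\hat I$, is zero. So equality holds for all $i$, and $\Omega=O$.

Thus $\mathcal U^+V_\mu$ does not depend on $\mu\in O$. Given $i$, choose $\mu$ with $\langle\mu,\alpha_i^\vee\rangle\le0$. The commutation relations then show that $\mathcal U^+V_\mu$ is stable under all $F_i^{(k)}$. It is therefore a submodule, and equals $V$. In the same way, $S$ is generated by its top vector under $\mathcal U^-$.

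Now put $z=t^h$, where $h$ is the Coxeter number. After rescaling the weight spaces of $V$ by powers of $t$, the twist multiplies every $E_i$ by $t$ and every $F_i$ by $t^{-1}$. As $t\to\infty$, the operators $t^{-n}\Delta E_i^{(n)}$ and $\Delta F_i^{(n)}$ tend to $E_i^{(n)}\otimes1$ and $1\otimes F_i^{(n)}$.

Take the submodule generated by the top vector, and its limit at $t=\infty$ in the Grassmannian. The limit contains the top vector and is stable under $\mathcal U^+\otimes\mathcal U^-$. So it is all of $V\otimes S$, and the submodule has full dimension. ∎

Let $\mathcal O$ be the ring of functions $f(z)/\prod_j(1-v^{s_j}z)$, with $f\in\mathbb A[z]$ and $s_j\in\mathbb Z$, that are regular at $z=\infty$. It is stable under $z\mapsto1/z$.

**Lemma 4.4.** *Let $V$ and $W$ be KR modules, each lying in some window.*

*(a) In bases of their lattices, $R_{V,W}(z)^{\pm1}$ has entries in $\mathcal O$.*

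*(b) If they lie in the same window and $V\otimes W$ is cyclic, then the reduction $\overline R_{V,W}(z)$ is regular at $z=1$. Moreover $\overline R_{V,V}(1)=1$.*

*Proof.* By (F5), $R_{V,W}$ is regular at $0$ and $\infty$. At a pole $z_0$, its leading coefficient is a nonzero module map on $V_{z_0}\otimes W$ that kills the top vector. So $V_{z_0}\otimes W$ is not cyclic, and it has a second dominant monomial. By Lemma 4.1(b), some variable occurs in the $q$-characters of both factors. Hence $z_0=v^s$ for an integer $s$.

Under the hypotheses of (b) we get $0<|s|<2N$, so $q^s\ne1$.

Let $d(z)=\prod(1-v^{-s}z)$ be the denominator of $R_{V,W}$. Suppose that $dR_{V,W}$ does not have entries in $\mathbb A[z]$. Multiply it by the least power of $v-q$ that makes it integral, and reduce. The result is a nonzero module map on $\overline V_z\otimes\overline W$ that kills the top vector. This contradicts Lemma 4.3.

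This proves (a), using (1) for the inverse, and the regularity in (b). Finally, $V\otimes V$ is simple and $R_{V,V}(1)$ fixes its top vector, so $R_{V,V}(1)=1$. ∎

The next proof adapts an argument of [KKKO].

**Lemma 4.5.** *Let $V_1,\dots,V_n$ be KR modules in one window, with $V_i\otimes V_j$ cyclic for $i<j$. Then $\overline V_1\otimes\dots\otimes\overline V_n$ is cyclic. If $V_1\otimes\dots\otimes V_n$ is simple, so is this reduction.*

*Proof.* Put $V=\overline V_1$ and $M=\overline V_2\otimes\dots\otimes\overline V_n$, with top vectors $u$ and $w$. By induction, $M$ is cyclic. Let $S=\mathcal U\cdot(u\otimes w)$.

By Lemma 4.3, the module map
$$(1\otimes\overline R_{V,M}(z))(\overline R_{V,V}(z)\otimes1):V_z\otimes V\otimes M\to V\otimes M\otimes V_z$$
sends $V_z\otimes S$ into $S\otimes V_z$. By Lemma 4.4 we may set $z=1$, where the map becomes $1\otimes\overline R_{V,M}(1)$. For every $x\in V$, it sends $x\otimes u\otimes w$ to $x\otimes w\otimes u$. Hence $V\otimes w\subset S$.

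The set $\{w'\in M:V\otimes w'\subset S\}$ is a submodule of $M$. This follows from the identity
$$x\otimes bw'=\sum b_{(2)}\cdot\big(\mathsf S^{-1}(b_{(1)})x\otimes w'\big),\qquad b\in\mathcal U,$$
where $\mathsf S$ is the antipode. Therefore $S=V\otimes M$.

Suppose the generic product is simple. Then all pairwise products are simple, because the Grothendieck ring is commutative. The same holds for the dual product, which lies in a shifted window. So the reduction and its dual are both cyclic.

A proper submodule misses the highest weight space, hence all weight spaces in its Weyl orbit. Its annihilator then contains the top vector of the dual. So the submodule is zero. ∎

**Proof of Theorem A.** We show by induction on the highest weight that a simple $\mathcal U$-module $L$ in the window has a good filtration.

Let $M$ be a standard module in the window whose highest monomial specializes to that of $L$, with the tensor product lattice. By Lemma 4.2 and (F7), $\overline M$ has a good filtration. By (F2) and Lemma 4.5, it is cyclic. So there is an exact sequence
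$$0\to M'\to\overline M\to L\to0.$$
By (∗), (F6) and Lemma 4.1(a), the composition factors of $M'$ lie in the same window. Their highest weights are smaller than that of $L$. So $M'$ has a good filtration, and by (F7) so does $L$.

The dual $L^*$ is a submodule of $\overline M^{\,*}$, which is a tensor product of reductions of fundamental modules in a shifted window. So $L^*$ lies in that window and has a good filtration. Thus $L$ is tilting, and so is every extension of such modules.

The modules in a window are closed under tensor products, by Lemma 4.1(a) and (∗). The functor $F$ is exact because short exact sequences of tilting modules split. ∎

**Proposition 4.6.** *The objects $X^{(a)}_m$, with the images of the maps $\overline R$, form a Baxterized family. Its poles lie in $q^{\mathbb Z}$, the constants $k_{V,W}$ are roots of unity, and $R_{V,V}(1)=1$.*

*Let $A$ and $B$ be tensor products of KR modules, each factor lying in a window, and give them the product lattices. Let $\varphi:A\to B$ be a module map that preserves the lattices and has nonzero reduction. Then its image in $\mathcal C(\mathfrak g,\ell)$ is compatible, and $\gamma_W$ is the reduction of $f_{B,W}/f_{A,W}$.*

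*Proof.* The maps $\overline R(z)$ are $\mathcal U(\mathfrak g)$-linear maps between tilting modules, so they pass to $\mathcal C(\mathfrak g,\ell)$. The first paragraph follows from (F5) and Lemma 4.4, since the braiding multiplies a product of top vectors by a rational power of $q$.

Naturality in (F5) gives (7) for generic $v$, with $\gamma=f_{B,W}/f_{A,W}$. Some matrix entry of $\varphi$ is a unit of $\mathbb A$. So Lemma 4.4(a) shows that $\gamma^{\pm1}\in\mathcal O$. Its reduction is therefore finite and nonzero at $0$ and $\infty$. ∎

## 5. Proof of Theorem B

Fix $a$, and omit it from the notation where possible. Identify coweights with weights using the form $(\,|\,)$ for which long roots have square length 2. Then $\omega_a^\vee=t_a\omega_a$. Let $j\in\hat I$ be the special node with $\omega_j\equiv\omega_a^\vee$ modulo the coroot lattice $Q^\vee$, where $\omega_0=0$.

We need two more known facts.

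**(F8)** Let $\mathrm{KR}_m$ be the $\mathfrak g[t]$-module generated by a vector $u_m$ of weight $m\omega_a$ with relations
$$\mathfrak n^+[t]u_m=t\mathfrak h[t]u_m=0,\qquad f_b^{\,m\delta_{ab}+1}u_m=0,\qquad(f_a\otimes t)u_m=0.$$
Its character is $Q_m$ [DK, Ke, Nao]. For $m=t_ak$ it is a Demazure submodule of the integrable module $L(k\Lambda_j)$ [FL, CV].

Thus $\mathrm{KR}_{t_ak}^*=H^0(\mathcal X,\mathcal L^k)$, for a Schubert variety $\mathcal X$ and an ample line bundle $\mathcal L$ that do not depend on $k$. On every Schubert subvariety of $\mathcal X$, and for $k\ge0$, the bundle $\mathcal L^k$ has no higher cohomology. The dual of its space of sections has character
$$\partial_{i_1}\cdots\partial_{i_n}e^{k\omega_j},\qquad\text{where}\quad\partial_if=\frac{f-e^{-\alpha_i}s_if}{1-e^{-\alpha_i}}\tag{13}$$
[Ku, Ch. 8]. Here $s_0\mu=\mu-(\langle\mu,\alpha_0^\vee\rangle+k)\alpha_0$, and the word $i_1\dots i_n$ does not depend on $k$.

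**(F9)** [Le, §2] For $\lambda\in P_\ell$, define a regular element $g_\lambda$ of the maximal torus $\mathbb T$ by
$$e^\mu(g_\lambda)=\exp\big(-2\pi i(\mu|\lambda+\rho)/(\ell+h^\vee)\big).$$
Then $\beta(f)=0$ if and only if $f(g_\lambda)=0$ for all $\lambda$. The simple object $\ell\omega_j$ is invertible, and its character takes the value $e^{-2\pi i(\omega_j|\lambda)}$ at $g_\lambda$.

### Step 1: $Z_a$ is the simple object $\ell\omega_j$

Define a linear map $\hat\beta$ on the group ring of the weight lattice as follows. Put $\hat\beta(e^\mu)=\operatorname{sgn}(w)[w\cdot\mu]$ if $w\cdot\mu\in P_\ell$ for some $w$ in the affine Weyl group, acting by the level-$\ell$ dot action. Otherwise put $\hat\beta(e^\mu)=0$.

At level $k=\ell$, the element $\partial_ie^\mu-e^\mu$ is invariant under the dot action of $s_i$. For example, if $s_i\mu=\mu-n\alpha_i$ with $n\ge0$, it equals $e^{\mu-\alpha_i}+\dots+e^{\mu-n\alpha_i}$. Since $\hat\beta$ is anti-invariant, $\hat\beta\partial_i=\hat\beta$ for all $i\in\hat I$.

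Applied to the finite Demazure formula, this shows that $\hat\beta$ sends the irreducible character of highest weight $\mu$ to $\hat\beta(e^\mu)$. That is the definition of $\beta$. Applied to (13), it then gives $x_{t_a\ell}=[\ell\omega_j]$.

### Step 2: parts 1 and 2

Let $m+m'\le t_a(\ell+h^\vee/2)$. Cut the standard module of $W_{m+m'}$ after $m$ factors. This shows that, for suitable $k$ and $k'$, the module $W_{m,k}\otimes W_{m',k'}$ is cyclic with quotient $W_{m+m'}$.

By uniqueness of lattices, the quotient map can be scaled to be surjective on lattices. Theorem A and Proposition 4.6 then give a compatible epimorphism, with the shifts understood,
$$X_m\otimes X_{m'}\to X_{m+m'}.\tag{14}$$

Take $m+m'=t_a\ell$. Since $Z_a\ne0$, part 1 follows. By Lemma 2.3 at $p=0$, $X_{m'}$ embeds in $X_m^*\otimes Z_a$. Exchanging $m$ and $m'$ shows that the dimensions agree, which proves part 2.

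For $0<m<t_a\ell$, every $(b,n,k)\in S(a,m)$ has $n\le t_b\ell$. So the Q-system gives
$$(\dim X_m)^2>\dim X_{m-1}\dim X_{m+1}.$$
Together with the symmetry, this proves the last sentence of Theorem B.

For $m=t_a\ell$, every $(b,n,k)\in S(a,m)$ has $n=t_b\ell$. The Q-system now reads
$$1=\dim X_{m-1}\dim X_{m+1}+1.$$
So $X_{t_a\ell+1}=0$. By (14),
$$X_m=0\qquad\text{for }t_a\ell<m\le t_a(\ell+h^\vee/2).\tag{15}$$

### Step 3: part 4

**Lemma 5.1.** *For $0\le s<t_a$ there is a finite expansion*
$$Q_{t_ak+s}=\sum_{\mu\in\omega_a^\vee+Q^\vee}c_{s,\mu}\,e^{k\mu}\qquad(k\ge0),\tag{16}$$
*where the $c_{s,\mu}$ are rational functions on $\mathbb T$, independent of $k$ and without poles at regular elements.*

*Proof.* Expanding (13) gives an expression of this form, whose denominators are products of factors $1-e^\alpha$ with $\alpha$ a root. This settles the case $s=0$.

Let $s>0$. The maps $u_{m+m'}\mapsto u_m\otimes u_{m'}$ make $\bigoplus_m\mathrm{KR}_m^*$ a commutative graded algebra. It is a domain, because its graded pieces embed multiplicatively in the domain $U(\mathfrak n^-[t])^*$.

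So multiplication by a nonzero element of $\mathrm{KR}^*_{t_a-s}$ embeds $\bigoplus_k\mathrm{KR}^*_{t_ak+s}$ in the Noetherian ring $\bigoplus_kH^0(\mathcal X,\mathcal L^k)$. This module is therefore finitely generated, and it defines a $\mathbb T$-equivariant coherent sheaf $\mathcal F$ on $\mathcal X$. For large $k$, the character of $\mathrm{KR}^*_{t_ak+s}$ is $\chi(\mathcal X,\mathcal F\otimes\mathcal L^k)$.

In equivariant K-theory, $\mathcal F$ is a combination of structure sheaves of Schubert subvarieties, with coefficients in the character ring of $\mathbb T$. So (13) gives (16) for large $k$.

Let $\widetilde Q^{(a)}_m$ be defined by the right side of (16) for all $m\in\mathbb Z$. These functions satisfy the Q-system for large $m$. An identity between exponential sums in $k$ that holds for large $k$ holds for all $k$, so they satisfy it for all $m$.

At long nodes, $\widetilde Q_m=Q_m$ for all $m\geq0$, by the case $s=0$. At short nodes the same follows by downward induction on $m$. Indeed, since $Q^{(a)}_{m+1}\ne0$, the Q-system determines $Q^{(a)}_{m-1}$ from values at long nodes and values of index at least $m$ at short nodes. ∎

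For $\mu\in\omega_a^\vee+Q^\vee$ we have
$$e^{(\ell+h^\vee)\mu}(g_\lambda)=(-1)^{\langle2\rho,\omega_a^\vee\rangle}e^{-2\pi i(\omega_j|\lambda)}.$$
With (16) and (F9), this proves part 4. The same periodicity holds for $\widetilde Q_m(g_\lambda)$, for all $m\in\mathbb Z$.

### Step 4: part 3

Put $E_k=\widetilde Q_{t_ak}$ for $k\in\mathbb Z$. These functions do not depend on $\ell$. We claim that
$$E_k=0\qquad\text{for }-h^\vee<k<0.\tag{17}$$

Let $n$ be the number of terms in (16) for $s=0$, and work at any level $\ell\ge2n$. By part 2,
$$E_{\ell-k}(g_\lambda)=e^{-2\pi i(\omega_j|\lambda)}E_k(g_\lambda^{-1})\qquad(0\le k\le\ell).$$
Each side is a combination of at most $n$ exponentials in $k$. By the Vandermonde determinant, the identity holds for all $k\in\mathbb Z$.

Let $1\le i\le h^\vee/2$. By (15), $E_{\ell+i}$ vanishes at $g_\lambda^{\pm1}$. The identity above gives $E_{-i}(g_\lambda)=0$, and periodicity gives $E_{i-h^\vee}(g_\lambda)=0$. As $\ell\ge2n$ and $\lambda$ vary, the $g_\lambda$ are Zariski dense in $\mathbb T$. This proves (17).

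Return to an arbitrary level $\ell$. Periodicity and (17) give $x^{(a)}_{t_ak}=0$ for all $a$ and all $\ell<k<\ell+h^\vee$.

It remains to treat short nodes and $m=rk+s$, where $0<s<r$ and $\ell\le k<\ell+h^\vee$. Evaluate all characters at a fixed $g_\lambda$. The short nodes form a chain $a_1,\dots,a_n$, with $a_1$ adjacent to a long node $b$. The Q-system reads
$$(Q^{(a_i)}_m)^2=Q^{(a_i)}_{m-1}Q^{(a_i)}_{m+1}+Q^{(a_{i-1})}_mQ^{(a_{i+1})}_m,$$
with the conventions $Q_m^{(a_{n+1})}=1$ and $Q^{(a_0)}_m=(Q^{(b)}_k)^{r-s}(Q^{(b)}_{k+1})^s$. One of $k$ and $k+1$ lies strictly between $\ell$ and $\ell+h^\vee$, so $Q^{(a_0)}_m=0$.

- If $r=2$, the first product on the right also vanishes. So $Q^{(a_1)}_m,Q^{(a_2)}_m,\dots$ vanish in turn.
- If $r=3$, then $n=1$, and the equations are $Q_{3k+1}^2=Q_{3k}Q_{3k+2}$ and $Q_{3k+2}^2=Q_{3k+1}Q_{3k+3}$. One of $Q_{3k}$ and $Q_{3k+3}$ is zero, so $Q_{3k+1}=Q_{3k+2}=0$.

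This completes the proof of Theorem B. ∎

## 6. The RSOS models

### Proof of Theorem D

Proposition 4.6 gives the Baxterized family, and with Theorem C it gives the first two assertions of part 1.

**Crossing.** By (F1), there is an evaluation map $W^{(a^*)}_{m,\pm H}\otimes W^{(a)}_m\to\mathbb C(v)$, for one choice of sign. By Lemma 4.2 it can be scaled to a perfect pairing of lattices.

Its image $e:V'_\xi\otimes V\to1$ in $\mathcal C(\mathfrak g,\ell)$ is a compatible duality pairing. It is an epimorphism because $V\ne0$. Put $\omega=e\circ J_{V',V}(\xi)$. Then (4) is (12) with $Z=1$. Since $\dim\mathbf V'_{\mu\lambda}=\dim\mathbf V_{\lambda\mu}$, Lemma 2.3 shows that $\omega$ is nondegenerate.

**The weights are not scalar.** Suppose $\mathsf R_{V,V}(z)$ is scalar. Then (4) and nondegeneracy show that $\mathsf R_{V',V}(\xi z)$ kills $\ker\omega$. This map is generically invertible, so $\omega$ is injective and $\dim V=1$. By Theorem B this fails for $0<m<t_a\ell$.

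**Transfer matrices.** Fix members $W_1,\dots,W_n$ of the family and inhomogeneities $w_1,\dots,w_n\in\mathbb C^\times$. Put $\mathbf H=\mathbf W_1\otimes\dots\otimes\mathbf W_n$. The space of periodic rows is $\bigoplus_\lambda\mathbf H_{\lambda\lambda}$.

For a member $A$ of the enlarged family, let
$$L_A(z):\mathbf A\otimes\mathbf H\to\mathbf H\otimes\mathbf A$$
be the composite of the maps $\mathsf R_{A,W_i}(z/w_i)$. The transfer matrix $T_A(z)$ is its partial trace [FeR]. Explicitly, the block $\mathbf H_{\mu\mu}\to\mathbf H_{\lambda\lambda}$ of $T_A(z)$ is the trace over $\mathbf A_{\lambda\mu}$ of the block
$$\mathbf A_{\lambda\mu}\otimes\mathbf H_{\mu\mu}\to\mathbf H_{\lambda\lambda}\otimes\mathbf A_{\lambda\mu}$$
of $L_A(z)$. Put $T^{(a)}_m=T_{X^{(a)}_m}$.

The partial trace of $(L_U(xz)\otimes1)(1\otimes L_V(z))$ is $T_U(xz)T_V(z)$. Partial traces are unchanged under conjugation by a graded isomorphism of the auxiliary space. Conjugating by $\mathsf R_{U,V}(x)$ for generic $x$ shows that the transfer matrices commute. Conjugating by $J_{U,V}(x)$ and using (11) gives
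$$T_{U_x\otimes V}(z)=T_U(xz)T_V(z)\qquad(|x|=1).\tag{18}$$

**The T-system.** Let $1\le m\le t_a\ell$ and $A=W^{(a)}_{m,0}\otimes W^{(a)}_{m,2d_a}$. Let $B$ and $S$ be its composition factors, in the order listed in (F4). All three modules lie in one window.

By Lemma 4.5, $B$ and $S$ have simple reductions. So the lattices induced on them by that of $A$ are multiples of the product lattices. The generic exact sequence therefore reduces to an exact sequence of $\mathcal U$-modules. By Theorem A and Proposition 4.6, it gives an exact sequence of compatible morphisms in $\mathcal C(\mathfrak g,\ell)$.

By (F2) and (F5), $f_{M,W}$ depends only on the highest monomial of $M$, and does so multiplicatively. Hence $f_{B,W}=f_{A,W}$. By (F4), the reduction of $f_{S,W}/f_{A,W}$ is $\prod_{j=0}^{m-1}\gamma_W(q_a^{2j}z)$, where $\gamma_W$ is this function for $m=1$. Put
$$g_a(z)=\prod_{i=1}^n\gamma^{\rm ell}_{W_i}(z/w_i).$$

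By Lemma 2.1, $L_A(z)$ is block triangular in the auxiliary space. Its diagonal blocks are $L_B(z)$ and $\prod_{j=0}^{m-1}g_a(q_a^{2j}z)\,L_S(z)$. Taking partial traces and using (18) gives (5). The truncation $T^{(a)}_{t_a\ell+1}=0$ holds because $X^{(a)}_{t_a\ell+1}=0$. ∎

### Proof of Corollary E

We use the following result of [AF, §§3.1, 5.3], written in the variable $z=e^{2\pi iu/N}$. Let $\mathsf R$ satisfy (1) on a $\pi$-graded space $\mathbf V$ and have a power series expansion in $z$ and $p/z$. Let $\omega$ be a nondegenerate pairing on $\mathbf V$ with inverse $\sigma:\mathbf1\to\mathbf V\otimes\mathbf V$. Suppose that (4) and
$$(\mathsf R_{V,W}(z)\otimes1)(1\otimes\mathsf R_{V,W}(\xi z))(\sigma\otimes1)=\alpha_W(z)\,1\otimes\sigma\tag{19}$$
hold for $W=V'=V$. Then the RTT relations and the two crossing relations for $T$ define a $\pi^2$-graded Hopf algebra.

In our case all poles of $R$ lie on the unit circle. So by (2), $\mathsf R$ is holomorphic in $(z,p/z)$ on the unit bidisc. The same is true of $\alpha_W^{\pm1}$.

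It remains to check (19). Equation (4) says that
$$(1\otimes1\otimes\omega)(1\otimes\mathsf R_{V,W}(\xi z)\otimes1)(\sigma\otimes1\otimes1)=\alpha_W(z)\,\mathsf R_{V,W}(z)^{-1}.$$
Tensor on the right with $1_{\mathbf V}$ and precompose with $1_{\mathbf W}\otimes\sigma$. This gives (19) for every $W$, so the Hopf algebra exists.

Finally, let $W=X^{(b)}_n$ and $w\in\mathbb C^\times$. Send $T(z)$ to $\mathsf R_{V,W}(z/w)$, and send the central generators to $\alpha_W(z/w)^{\pm1}$. The defining relations become (1), (4) and (19), so this is a representation. ∎
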